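\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Julia sets of conservative H\'enon maps]{On connectivity of Julia sets of conservative complex H\'enon maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a polynomial automorphism of $\C^2$ with positive entropy whose Jacobian has modulus one. We prove that the Julia set of $f$ is disconnected, and that almost every point with respect to the measure of maximal entropy is a component of the filled Julia set. This decides the case left open in the connectivity theory of Bedford and Smillie. Together with their results, it shows that the positive Lyapunov exponent of this measure is strictly larger than the entropy.
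\end{abstract}

\maketitle

\section{Introduction}

We study the dynamics of a polynomial automorphism $f:\C^2\to\C^2$ of positive entropy. By \cite{FM}, after a polynomial change of coordinates $f$ is a {\it H\'enon map}
$$f=h_m\circ\cdots\circ h_1,\qquad h_n(x,y)=(p_n(x)-b_ny,\ x),$$
where $b_n\neq0$ and $p_n$ is a monic polynomial of degree $d_n\ge2$ with no term of degree $d_n-1$. The degree of $f$ is $d=d_1\cdots d_m$, and its Jacobian is the constant $\Jac f=b_1\cdots b_m$. The map is {\it dissipative} if $|\Jac f|<1$ and {\it conservative} if $|\Jac f|=1$.

Let $K^+$ and $K^-$ be the sets of points with bounded forward and backward orbits, respectively. Put $U^\pm=\C^2\setminus K^\pm$ and $J^\pm=\partial K^\pm$. The filled Julia set and the Julia set of $f$ are
$$K=K^+\cap K^-,\qquad J=J^+\cap J^-.$$
The map $f$ has a unique measure of maximal entropy $\mu$. It is ergodic, its entropy is $\log d$, and its Lyapunov exponents satisfy
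\begin{equation}\label{exp}
\chi^+\ge\log d,\qquad \chi^-\le-\log d,\qquad \chi^++\chi^-=\log|\Jac f|,
\end{equation}
see \cite{BS3,BLS}.

For a polynomial of one variable, the Julia set is connected exactly when the B\"ottcher coordinate extends to the whole basin of infinity, so that all external rays are defined. Bedford and Smillie \cite{BS6} found the two-dimensional counterpart, which we recall as Theorem \ref{bs}. Dissipative maps with connected $J$ are abundant. They arise, for instance, by perturbing hyperbolic polynomials with connected Julia sets \cite{HO2}.

The conservative maps form the borderline case of this theory. If such a map had a connected Julia set, then both $f$ and $f^{-1}$ would have a full system of external rays, and both inequalities in (\ref{exp}) would be equalities. For uniformly hyperbolic maps this is known to be impossible \cite{BS7}. Without hyperbolicity the question was not decided in \cite{BS6,BS7}, and to our knowledge it has remained open. See \cite[Sect. 6]{CD} for recent criteria of disconnectedness, and \cite{X} for a survey of open problems on H\'enon maps. Here we answer the question in every degree and with no further assumptions.

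\begin{theorem}\label{main}
The Julia set of every conservative H\'enon map is disconnected.
\end{theorem}

At typical points the disconnectedness is as strong as possible.

\begin{theorem}\label{points}
Let $f$ be a conservative H\'enon map. Then, for $\mu$-almost every $z$, the component of $K$ containing $z$ is $\{z\}$.
\end{theorem}

\begin{remark}
One cannot replace ``almost every'' by ``every''. A conservative map may have a linearizable elliptic fixed point, and then $K$ has interior.
\end{remark}

Theorem \ref{main} also sharpens (\ref{exp}).

\begin{coro}\label{cor}
If $f$ is conservative, then $\chi^+>\log d$. For every H\'enon map, $\chi^+-\chi^->2\log d$.
\end{coro}

The proof of Theorem \ref{main} takes Sections \ref{prel}--\ref{proof}. Theorem \ref{points} and Corollary \ref{cor} are proved in Section \ref{last}.

The proof of Theorem \ref{points} adapts an argument of Levin and Przytycki \cite{LP}, who treat a different question, on invariant measures of infinitely renormalizable quadratic polynomials. They supply the points under study with an invariant family of external rays, enclose a ``small'' Julia set in a domain of controlled geometry, and reach a contradiction by moving this domain with the dynamics. In Theorem \ref{points} we choose the enclosing domains as they do, over a set of positive measure and by means of Pesin theory. In Theorem \ref{main} no such choice is needed, since for connected $J$ the rays of \cite{BS6} pass through every escaping point of $K^-$. These rays divide a slice of $K^-$ into ``small Julia sets'', which we enclose in sublevel domains of the Green function of $K^-$.

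The main ingredient is that the highest level at which these domains still separate the small Julia sets depends superharmonically on the slice. Passing to deeper and deeper small Julia sets, we obtain a lower bound for the Green function at the tangencies of the two foliations of $U^+\cap U^-$. (These tangencies were studied in \cite{BS5,LR}.) For a conservative map the bound is attained at infinity, so it is an identity. An expansion at infinity shows that the identity is false.

\section{Preliminaries}\label{prel}

Items (A) and (B) are standard \cite{FM,HO1,BS1}, and we only adapt the notation. The letter $C$ stands for various constants which do not depend on the index $n$.

{\bf (A)}. Extend $p_n,b_n,d_n$ to $n\in\Z$ with period $m$. We identify a point $z=(x_1,x_0)$ with the sequence $(x_n)_{n\in\Z}$ given by
\begin{equation}\label{rec}
x_{n+1}=p_n(x_n)-b_nx_{n-1}.
\end{equation}
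Then $f$ is the shift by $m$, and each pair $(x_n,x_{n-1})$ is a coordinate system on $\C^2$. For a large $R$, put
$$V_n^\pm=\{|x_n|>R,\ |x_n|\ge|x_{n\mp1}|\}.$$
Then $V_n^\pm\subset V_{n\pm1}^\pm$ and $U^\pm=\bigcup_nV_n^\pm$. Also,
\begin{equation}\label{filt}
\C^2=V_n^+\cup V_{n-1}^-\cup\{|x_n|,|x_{n-1}|\le R\}.
\end{equation}
The Green functions
$$G_n^\pm=\lim_{k\to\infty}\frac{\log^+|x_{n\pm(k+1)}|}{d_nd_{n\pm1}\cdots d_{n\pm k}}$$
are continuous and plurisubharmonic. They vanish exactly on $K^\pm$ and are pluriharmonic on $U^\pm$. They satisfy $G_{n\pm1}^\pm=d_nG_n^\pm$ and
\begin{equation}\label{upper}
G_n^\pm\le\log^+\max\{|x_n|,|x_{n\mp1}|\}+C.
\end{equation}

{\bf (B)}. The B\"ottcher functions $\varphi_n$ on $V_n^+$ and $\psi_n$ on $V_n^-$ are defined by
\begin{align*}
\log\frac{\varphi_n}{x_n}&=\sum_{k\ge0}\frac1{d_n\cdots d_{n+k}}\log\frac{x_{n+k+1}}{x_{n+k}^{d_{n+k}}},\\
\log\frac{\psi_n}{x_n}&=\sum_{k\ge0}\frac1{d_n\cdots d_{n-k}}\log\frac{b_{n-k}\,x_{n-k-1}}{x_{n-k}^{d_{n-k}}},
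\end{align*}
with principal values of the logarithms. Both are holomorphic and equal to $x_n+O(1)$. We have $\varphi_{n+1}=\varphi_n^{d_n}$ and $b_n\psi_{n-1}=\psi_n^{d_n}$. Moreover,
$$G_n^+=\log|\varphi_n|,\qquad G_n^-=\log|\psi_n|+\beta_n,$$
where the real constants $\beta_n$ have period $m$ and satisfy
\begin{equation}\label{beta}
d_n\beta_n=\beta_{n-1}-\log|b_n|.
\end{equation}
Summing over a period, we get
\begin{equation}\label{sum}
\sum_{n=1}^m(d_n-1)\beta_n=-\log|\Jac f|.
\end{equation}

{\bf (C)}. Fix a large $R_1$, the same for all $n$. For $|\xi|>R_1$ define the {\it slice}
$$D_n(\xi)=\{z\in V_n^+:\ \varphi_n(z)=\xi,\ |x_{n-1}|\le|\xi|/2\}.$$
As $\varphi_n=x_n+O(1)$, Rouch\'e's theorem shows that $\xi$ and $w=2x_{n-1}/\xi$ are holomorphic coordinates on the union of the slices. They identify this union with $\{|\xi|>R_1\}\times\overline\D$. If $|w|=1$, then $|x_{n-2}|\ge|\xi|^2/C$ by (\ref{rec}), and the point lies in $V_{n-2}^-$. Hence
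\begin{equation}\label{rim}
G_{n-2}^->\tfrac32\log|\xi|\quad\mbox{ on the boundary circle of }D_n(\xi).
\end{equation}

{\bf (D)}. For $\mu$-almost every $z$, the unstable manifold $W^u(z)$ is an immersed copy of $\C$, and we give it the topology of $\C$.

\begin{theorem}[\cite{BS6}]\label{bs}
Let $|\Jac f|\le1$. The following are equivalent:
\begin{enumerate}
\item $J$ is connected;
\item $\varphi_1$ extends from $J^-\cap V_1^+$ to a continuous function on $J^-\cap U^+$ such that $\varphi_1\circ f=\varphi_1^d$;
\item for $\mu$-almost every $z$, the set $K^+\cap W^u(z)$ has no compact components;
\item $\chi^+=\log d$.
\end{enumerate}
\end{theorem}

{\bf From here to the end of Section \ref{proof} we assume that $f$ is conservative and that $J$ is connected.}

For a conservative map, $K^+$ and $K^-$ have the same interior \cite{FM}. Therefore $L:=K^-\cap U^+$ coincides with $J^-\cap U^+$. On $L$ we define $\varphi_{1+km}=\varphi_1\circ f^k$ for $k\in\Z$, and then all other $\varphi_n$ by $\varphi_{n+1}=\varphi_n^{d_n}$. These functions are continuous on $L$. The arguments of the numbers $\varphi_n(z)$, $n\in\Z$, are the arguments of the external ray through $z$ at all past and future times.

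If $z\in L$ and $G_n^+(z)$ is large enough, then $z\in V_j^+$ for $n-m\le j\le n$, by (\ref{filt}) and (\ref{upper}). So the new $\varph_n(z)$ agrees with the one in (B). Increasing $R_1$, we may assume that this is so on $K^-\cap D_n(\xi)$.

\section{External rays and small Julia sets}

We begin with a lemma which involves no dynamics. Let $\Delta$ be a plane domain. Let $u\ge0$ be a continuous function on $\Delta\times\overline\D$, pluriharmonic on $\{u>0\}\cap(\Delta\times\D)$, and write $u_\xi=u(\xi,\cdot)$. Assume that $u(\xi,w)>T(\xi)$ for $|w|=1$, where $T$ is a positive harmonic function on $\Delta$. Assume also that a locally constant function, called the {\it label}, is given on the set $\{u=0\}$.

Let $s(\xi)$ be the infimum of $\max_\gamma u_\xi$ over all paths $\gamma\subset\overline\D$ that join two zeros of $u_\xi$ with different labels. If there is no such path, $s(\xi)=\infty$. Put
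$$S=\min\{s,T\}.$$

\begin{lemma}\label{super}
The function $S$ is positive, continuous and superharmonic.
\end{lemma}

\begin{proof}
(1) By the minimum principle, for $0<a\le T(\xi)$ every component of $\{u_\xi<a\}$ contains a zero of $u_\xi$.

Suppose that $\xi_k\to\xi$, $a_k\to a$, and that $X_k\subset\{u_{\xi_k}\le a_k\}$ are continua. Along a subsequence, the $X_k$ converge in the Hausdorff metric to a continuum $X\subset\{u_\xi\le a\}$. For each $a'>a$, the set $X$ lies in a single component of $\{u_\xi<a'\}$. A convergent sequence of zeros of $u$ eventually has the label of its limit.

Applied to almost optimal paths, this shows that $s$ is lower semicontinuous. It also shows that, when $s(\xi)<\infty$, some continuum in $\{u_\xi\le s(\xi)\}$ contains two zeros with different labels. The label is constant on a continuum of zeros, so $s(\xi)>0$.

(2) By (1), the set $O=\{(\xi,w):u(\xi,w)<S(\xi)\}$ is open. For $(\xi,w)\in O$, the component of $\{u_\xi<S(\xi)\}$ that contains $w$ has zeros, and they all have the same label. We assign this label to $(\xi,w)$.

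The extended label is locally constant on $O$. Indeed, let $(\xi_k,w_k)\to(\xi,w)\in O$, and choose $a$ with $u(\xi,w)<a<S(\xi)$. For large $k$ we have $u(\xi_k,w_k)<a<S(\xi_k)$, so $w_k$ is joined to a zero by a path in $\{u_{\xi_k}<a\}$. By (1), every limit of these paths is a continuum in $\{u_\xi\le a\}$ joining $w$ to a zero with the same label. So the labels of $(\xi_k,w_k)$ and $(\xi,w)$ eventually agree.

Consequently,
\begin{equation}\label{path}
S(\xi)\le\max_\gamma u_\xi
\end{equation}
for every path $\gamma$ in the fiber over $\xi$ whose ends lie in $O$ and have different labels. An almost optimal path for $\xi_0$ can thus be used for all nearby $\xi$. Hence $S$ is upper semicontinuous, and so it is continuous.

(3) Let $a=S(\xi_0)<T(\xi_0)$. Note that $u_\xi$ is not constant on any component of $\{u_\xi>0\}$. So near each point $c$ with $u_{\xi_0}(c)=a$ we have $u_{\xi_0}=a+\re v^l$, for some $l\ge1$ and some local coordinate $v$. There the set $\{u_{\xi_0}<a\}$ consists of $l$ sectors, and $\{u_{\xi_0}\le a\}$ is the union of their closures.

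If at every such $c$ all the sectors had the same label, the label would extend to a locally constant function on $\{u_{\xi_0}\le a\}$. This contradicts (1). So there is a critical point $c$ of $u_{\xi_0}$, with value $a$, at which two of the sectors have different labels.

(4) The zero set of the holomorphic function $\partial u/\partial w$ is an analytic curve in $\{u>0\}$ without vertical components. Near each of its points, apart from a discrete set of exceptional ones, it is the graph of a holomorphic function of $\xi$. The set $\{u(\xi,w)=S(\xi)\}$ lies in $\{u>0\}$ and is proper over $\Delta$. Hence it contains an exceptional point only over a discrete set $E\subset\Delta$.

Let $\xi_0\notin E$, and let $c$ be as in (3). Write $u=\re F$ near $(\xi_0,c)$, with $F$ holomorphic. Then $\partial F/\partial w$ is the product of $(w-c(\xi))^{l-1}$ and a non-vanishing function, where $c(\xi)$ is holomorphic. So $F=F(\xi,c(\xi))+v^l$ in suitable local coordinates $(\xi,v)$.

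Choose small $v',v''$ in two sectors with different labels, so that $(v')^l$ and $(v'')^l$ are negative. For $\xi$ near $\xi_0$, apply (\ref{path}) to the broken line $[v',0]\cup[0,v'']$. We obtain
$$S(\xi)\le\re F(\xi,c(\xi)),$$
with equality at $\xi_0$. Thus $S$ has a local harmonic majorant touching it at $\xi_0$. If $S(\xi_0)=T(\xi_0)$, then $T$ is such a majorant.

So $S$ is superharmonic on $\Delta\setminus E$. Being continuous, it is superharmonic on $\Delta$.
\end{proof}

We return to $f$. Put $G=G_{-1}^-$. For $N\ge2$ let $\nu=\nu_N=d_1\cdots d_{N-1}$, so that $\varphi_N=\varphi_1^{\nu}$. On $K^-\cap D_N(\xi)$ we have $\varphi_0^{d_0\nu}=\xi$. Hence this compact set splits into finitely many compact {\it small Julia sets}, on each of which $\varphi_0$ is constant.

Write $G=c_NG_{N-2}^-$, where $c_N=d_0\cdots d_{N-2}$. Let $S_N(\xi)$ be the smaller of two numbers: $\frac32c_N\log|\xi|$, and the infimum of $\max_\gamma G$ over the paths $\gamma\subset D_N(\xi)$ that join two different small Julia sets. Thus every component of $\{G<S_N(\xi)\}$ in the slice meets exactly one small Julia set.

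Locally in $\xi$ we can take $\varphi_0\,\xi^{-1/(d_0\nu)}$ as a label. By (\ref{rim}) and Lemma \ref{super},
$$S_N\mbox{ is positive and superharmonic on }\{|\xi|>R_1\}.$$

\begin{lemma}\label{low}
If $|\xi|^{1/\nu}$ is large, then $S_N(\xi)\ge\frac1\nu\log|\xi|-C$.
\end{lemma}

\begin{proof}
Let $V=\{|x_0|>R,\ |b_0x_{-1}|\le|x_0|^{d_0}/2\}$. Since $R$ is large, $V_0^+\subset V\subset V_1^+$, and $|\varphi_1/x_0^{d_0}-1|<3/4$ on $V$. So the formula $\varphi_0=x_0(\varphi_1/x_0^{d_0})^{1/d_0}$ extends $\varphi_0$ continuously from $V_0^+$ to $V$.

Suppose that $z\notin V$ and $G_1^+(z)$ is large. By (\ref{filt}), $z\in V_{-1}^-$. Moreover $|x_0|^{d_0}\le C|x_{-1}|$, and therefore $|x_1|\le C|x_{-1}|$. By (\ref{upper}) and (B), $G_1^+(z)\le G(z)+C$.

On $D_N(\xi)$ we have $G_1^+=\frac1\nu\log|\xi|$. So a path in this slice along which $G<\frac1\nu\log|\xi|-C$ stays in $V$. Along such a path $\varphi_0$ is continuous and $\varphi_0^{d_0\nu}=\xi$, so $\varphi_0$ is constant. Hence the path does not join different small Julia sets.
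\end{proof}

\begin{prop}\label{key}
For every $M>0$ there is $R_2$ with the following property. If $|\zeta|>R_2$ and $z$ is a critical point of $G|_{D_1(\zeta)}$ with $|x_0(z)|\le M$, then
$$G(z)\ge\log|\zeta|.$$
\end{prop}

\begin{proof}
At $z$ we have $b_0x_{-1}=-\zeta+O(1)$. So $a:=G(z)=\log|\zeta|+O(1)$.

Take two of the sectors of $\{G<a\}\cap D_1(\zeta)$ at $z$. They lie in different components $U',U''$ of this set. Indeed, otherwise a Jordan curve through $z$ in $\{G\le a\}$ would surround points where $G>a$, against the maximum principle. By (\ref{rim}) and the minimum principle, there are points $z'\in U'\cap K^-$ and $z''\in U''\cap K^-$.

We claim that $\varphi_0(z')\ne\varphi_0(z'')$. Assume that both values equal $\omega$, so that $\omega^{d_0}=\zeta$. By (B) and (D), both points lie in the disk $\{|x_0-\omega|\le C\}$ of the slice. On this disk $x_0$ and $b_0x_{-1}=p_0(x_0)-x_1$ are $O(|\zeta|^{1-1/d_0})$. By (\ref{upper}), on the whole disk
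$$G\le(1-1/d_0)\log|\zeta|+C<a$$
once $|\zeta|$ is large. This gives $U'=U''$, and the claim follows.

For every $N\ge2$ we have $D_1(\zeta)\subset D_N(\zeta^\nu)$, because $|x_{N-1}|\le|\zeta^\nu|^{1/2}+C$ on $D_1(\zeta)$. A path from $z'$ to $z''$ in $U'\cup\{z\}\cup U''$ therefore shows that
$$a\ge S_N(\zeta^\nu).$$
So far the required size of $|\zeta|$ does not depend on $N$.

The function $S_N(\xi)-\frac1\nu\log|\xi|$ is superharmonic on $\{|\xi|>R_1\}$. By Lemma \ref{low} it is bounded below near $\infty$. As $S_N>0$, its lower limit on the circle $|\xi|=R_1$ is at least $-\frac1\nu\log R_1$. By the minimum principle,
$$a\ge S_N(\zeta^\nu)\ge\log|\zeta|-\frac{\log R_1}{\nu_N}.$$
It remains to let $N\to\infty$.
\end{proof}

The choice of the index $0$ played no role. The proposition holds equally for $G_{n-1}^-$ on $D_{n+1}(\zeta)$, for every $n$.

\section{Lemmas}

Fix $M$ such that all zeros of all $p_n$ lie in the disk $\{|y|<M\}$. Their critical points then lie there as well. For $|x_n|\le M$ and large $|x_{n+1}|$, put
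$$H_n=\log\frac{-b_n\psi_{n-1}}{\varphi_{n+1}}.$$
By (B) and (\ref{beta}),
\begin{equation}\label{diff}
G_{n-1}^--G_{n+1}^+=\re H_n+d_n\beta_n.
\end{equation}
We regard $H_n$ as a function of $x=x_{n+1}$ and $y=x_n$. Since the polynomials are centered, here $\varphi_{n+1}=x(1+O(x^{-2}))$ and $\psi_{n-1}=x_{n-1}(1+O(x^{-2}))$. Also $-b_nx_{n-1}=x-p_n(y)$. Hence $xH_n$ is holomorphic in $(1/x,y)$ up to $1/x=0$, where it equals $-p_n(y)$.

\begin{lemma}\label{rigid}
For every $n$ we have $|b_n|=1$ and $p_n(y)=y^{d_n}$. Moreover, near $(1/x,y)=(0,0)$,
\begin{equation}\label{power}
H_n=x^{-1}(y-c(x))^{d_n}\,W(x,y).
\end{equation}
Here $c$ is holomorphic in $1/x$ with $c(\infty)=0$, and $W$ is holomorphic in $(1/x,y)$ and does not vanish.
\end{lemma}

\begin{proof}
Use $\zeta=\varphi_{n+1}$ in place of $x$ as a coordinate. As $\zeta\to\infty$, the functions $-\zeta H_n(\zeta,\cdot)$ converge to $p_n$ uniformly on $\{|y|\le M\}$. So for large $\zeta$ the function $H_n(\zeta,\cdot)$ has $d_n$ zeros and $d_n-1$ critical points $c_j(\zeta)$ in this disk, counted with multiplicity. By (\ref{diff}) and Proposition \ref{key},
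$$\re H_n(\zeta,c_j(\zeta))\ge-d_n\beta_n.$$
Letting $\zeta\to\infty$, we get $\beta_n\ge0$ for every $n$. Since $f$ is conservative, (\ref{sum}) forces $\beta_n=0$ for every $n$. Then $|b_n|=1$ by (\ref{beta}).

Each $c_j$ is a holomorphic function of some root $\tau=\zeta^{-1/k}$ near $\tau=0$. The function $H_n(\zeta,c_j(\zeta))$ is holomorphic in $\tau$, vanishes at $\tau=0$, and has non-negative real part. By the open mapping theorem it vanishes identically.

So every critical point of $H_n(\zeta,\cdot)$ is a zero. If there are $l$ distinct zeros, they account for $d_n-l$ critical points. Hence $l=1$: there is a single zero, of multiplicity $d_n$, and it depends holomorphically on $1/\zeta$. In the limit, $p_n$ has a single zero, and as $p_n$ is centered, $p_n(y)=y^{d_n}$. Returning to the coordinates $(1/x,y)$ by the implicit function theorem, we get (\ref{power}).
\end{proof}

Replace $x_n$ by $x_n/\lambda_n$, where $\lambda_0=\lambda_1=1$ and $\lambda_{n+1}=b_n\lambda_{n-1}$. Then (\ref{rec}) becomes
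\begin{equation}\label{sym}
x_{n+1}+x_{n-1}=x_n^{d_n}/B_n,\qquad|B_n|=1.
\end{equation}
The sequence $(B_n)$ need not be periodic. {\bf We use these coordinates until the end of Section \ref{proof}.} Formula (\ref{power}) keeps its form, now with $W=-1/B_n$ at $(1/x,y)=(0,0)$. By (B),
\begin{equation}\label{H}
H_0=\log(-x_{-1}/x_1)+\Phi^-(x_{-1},x_0)-\Phi^+(x_1,x_0),
\end{equation}
where
$$\Phi^\pm=\sum_{k\ge1}\frac1{d_{\pm1}\cdots d_{\pm k}}\log\Big(1-B_{\pm k}\,\frac{x_{\pm(k-1)}}{x_{\pm k}^{d_{\pm k}}}\Big).$$
Put
$$r_n=(-1)^{d_{n+1}}B_{n+1}/B_{n-1}.$$

\begin{lemma}\label{first}
For every $n$:
\begin{enumerate}
\item $d_{n+1}=d_{n-1}$;
\item if $d_n\ge3$, then $r_n=1$ and $r_{n-1}r_{n+1}=-1$;
\item if $d_n=2$, then
\begin{equation}\label{E}
2d_{n+1}\Big(r_nr_{n+1}+\frac1{r_{n-1}r_n}\Big)+r_n+\frac1{r_n}-2=0.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
We take $n=0$, and abbreviate $e=d_1$, $e'=d_{-1}$, $g=d_2$, $g'=d_{-2}$. Write $H_0=\sum_ja_j(x)y^j$, and let $\ord$ denote the order of vanishing at $x=\infty$.

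By (\ref{power}), either $c\equiv0$, and then $a_j\equiv0$ for all $j<d_0$, or
\begin{equation}\label{ord}
\ord a_j=1+k(d_0-j)\quad\mbox{ for }0\le j\le d_0,\mbox{ where }k=\ord c\ge1.
\end{equation}
If $d_0=2$, then (\ref{power}) also gives
\begin{equation}\label{disc}
a_0=-\tfrac14B_0\,x\,a_1^2\,(1+o(1)).
\end{equation}

Now we compute the same coefficients from (\ref{H}). Modulo $y^{d_0}$ we may put $x_{-1}=-x$. The first term of $\Phi^+$ is $\frac1e\log(1-B_1yx^{-e})$. The sum of the other terms is
$$-\frac{B_2}{eg}\,x\,x_2^{-g}\,(1+o(1)),\qquad x_2=x^e/B_1-y,$$
uniformly in the disk $|y|\le|x|^e/2$. By Cauchy's estimates, the coefficient of $y^j$ in this sum is $O(x^{1-eg-je})$. The same applies to $\Phi^-$. Therefore
\begin{equation}\label{a0}
a_0=\frac{B_2B_1^g}{eg}x^{1-eg}(1+o(1))-\frac{B_{-2}B_{-1}^{g'}}{e'g'}(-x)^{1-e'g'}(1+o(1)),
\end{equation}
and, for $1\le j<d_0$,
\begin{equation}\label{aj}
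a_j=\frac{(B_1x^{-e})^j}{je}-\frac{(B_{-1}(-x)^{-e'})^j}{je'}+O(x^{1-eg-je})+O(x^{1-e'g'-je'}).
\end{equation}

Assume first that $e=e'$ and $r_0=1$. Then the two main terms of $a_1$ cancel, and $\ord a_1>e\min\{g,g'\}-1$. Either $a_0\equiv0$, or $\ord a_0>\ord a_1$ by (\ref{ord}). In both cases the two main terms in (\ref{a0}) must cancel. This means that $g=g'$ and $B_2=-B_{-2}$, that is, $r_{-1}r_1=-1$.

Assume now that $e\ne e'$ or $r_0\ne1$, and let $e_*=\min\{e,e'\}$. By (\ref{aj}), $\ord a_1=e_*$ and $\ord a_{d_0-1}\ge(d_0-1)e_*$. By (\ref{ord}), $\ord a_{d_0-1}\le\ord a_1$. Hence $d_0=2$.

If $e<e'$, then (\ref{disc}) says that $a_0$ has order $2e-1$ and a leading coefficient of modulus $1/(4e^2)$. By (\ref{a0}), this order requires $g=2$, and then the modulus is $1/(2e)$. This is a contradiction. The case $e>e'$ is symmetric, so $e=e'$.

This proves (1) and (2) for $n=0$, hence for all $n$. Finally, let $d_0=2$. Then $g=g'=2$ by (1). Comparing the coefficients of $x^{1-2e}$ in (\ref{disc}), we get
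$$2e\,(B_2B_1^2+B_{-2}B_{-1}^2)+B_0\,(B_1-(-1)^eB_{-1})^2=0.$$
Division by $(-1)^eB_0B_1B_{-1}$ gives (\ref{E}).
\end{proof}

When all the degrees equal $2$, the equations (\ref{E}) do have solutions of modulus one. To exclude them we need one more term of the expansion.

\begin{lemma}\label{second}
It is impossible that $d_n=2$ for all $n$ and $r_n$ is independent of $n$.
\end{lemma}

\begin{proof}
Assume the contrary. Multiplying all even $x_n$ by one constant of modulus one, and all odd $x_n$ by another, changes neither the form of (\ref{sym}) nor the functions $H_n$. In this way we arrange that $B_0=1$ and $B_1B_{-1}=1$. Then $B_n=\rho^n$ for all $n$, where $\rho=e^{i\theta}$ and $\rho^2=r_n$.

Let $\eta=xy$ be bounded, and put $\epsilon=x^{-3}$. The $k$-th term of $\Phi^+(x,y)$ is $2^{-k}\log(1-u_k)$, where
$$u_1=\rho\eta\epsilon,\qquad u_2=\rho^4\epsilon\,(1-u_1)^{-2},\qquad u_3=\rho^{10}\epsilon^2+O(\epsilon^3).$$
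The remaining terms add up to $O(\epsilon^4)$. So
\begin{equation}\label{Phi}
\Phi^+=-\epsilon\Big(\frac{\rho\eta}2+\frac{\rho^4}4\Big)-\epsilon^2\Big(\frac{\rho^2\eta^2}4+\frac{\rho^5\eta}2+\frac{\rho^8+\rho^{10}}8\Big)+O(\epsilon^3).
\end{equation}
The function $\Phi^-$ is given by the same formula with $1/\rho$ in place of $\rho$.

We pass to the symmetric coordinate $X=(x_1-x_{-1})/2$, and from now on we put $\eta=Xy$ and $\epsilon=X^{-3}$. Then
$$x_{\pm1}=\pm X\,(1\pm\eta^2\epsilon/2),\qquad\log(-x_{-1}/x_1)=-\eta^2\epsilon+O(\epsilon^3).$$
Substitution in (\ref{Phi}) gives
\begin{multline*}
\Phi^+(x_1,y)=-\epsilon\Big(\frac{\rho\eta}2+\frac{\rho^4}4\Big)\\
+\epsilon^2\Big(\frac{\rho\eta^3}2+\frac{3\rho^4\eta^2}8-\frac{\rho^2\eta^2}4-\frac{\rho^5\eta}2-\frac{\rho^8+\rho^{10}}8\Big)+O(\epsilon^3).
\end{multline*}
To get $\Phi^-(x_{-1},y)$, replace $(\rho,\eta,\epsilon)$ by $(1/\rho,-\eta,-\epsilon)$. By (\ref{H}),
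$$H_0=\epsilon P(\eta)+\epsilon^2Q(\eta)+O(\epsilon^3),$$
where
\begin{align*}
P(\eta)&=-\eta^2+i\eta\sin\theta+\tfrac12\cos4\theta,\\
Q(\eta)&=-\eta^3\cos\theta+i\eta^2\big(\tfrac12\sin2\theta-\tfrac34\sin4\theta\big)+\eta\cos5\theta+\tfrac i4(\sin8\theta+\sin10\theta).
\end{align*}

By (\ref{power}), $H_0$ vanishes to the second order along a curve on which $y=O(1/X)$. So for every large $X$ the function $\eta\mapsto H_0$ has a double zero, and this zero stays bounded. It must be $\eta_0+O(\epsilon)$, where $\eta_0=\frac i2\sin\theta$ is the critical point of $P$. It follows that $P(\eta_0)=Q(\eta_0)=0$.

Let $t=\cos2\theta$. The equation $P(\eta_0)=0$ reads $\cos4\theta=\frac12\sin^2\theta$, that is,
\begin{equation}\label{t}
8t^2+t-5=0.
\end{equation}
Next,
\begin{align*}
\frac{Q(\eta_0)}{i\sin2\theta}&=-\frac{1-t}{32}+\frac{3t(1-t)}{16}+\frac{4t^2-2t-1}4+\frac{16t^4+8t^3-12t^2-4t+1}4\\
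&=\frac{(8t^2+t-5)(32t^2+12t+1)+3-23t}{64}.
\end{align*}
The roots of (\ref{t}) are irrational. Hence $\sin2\theta\ne0$ and $3-23t\neq0$, so $Q(\eta_0)\ne0$. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

We assumed that $f$ is conservative and $J$ is connected. By Lemma \ref{first}(1), the degree $d_n$ depends only on the parity of $n$. Recall that $|r_n|=1$.

{\bf Case A}: {\it $d_n\ge3$ for all $n$.} By Lemma \ref{first}(2), all $r_n$ equal $1$, while $r_{n-1}r_{n+1}=-1$. This is absurd.

Otherwise, after a shift of indices, we are in

{\bf Case B}: {\it $d_n=2$ for even $n$.} Let $e$ be the common value of $d_n$ for odd $n$.

{\bf B1}: $e\ge3$. By Lemma \ref{first}(2), $r_n=1$ for odd $n$, and $r_0r_2=-1$. Thus $\re r_2=-\re r_0$. On the other hand, (\ref{E}) gives $\re r_n=1/(2e+1)$ for every even $n$. This is a contradiction.

{\bf B2}: $e=2$. Put $q_n=r_nr_{n+1}$. Equation (\ref{E}) holds for all $n$, and it says that
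\begin{equation}\label{q}
\im q_n=\im q_{n-1},\qquad\re q_n+\re q_{n-1}=\tfrac12(1-\re r_n)\ge0.
\end{equation}
Since $|q_n|=1$, the number $a=|\re q_n|$ does not depend on $n$.

Suppose that $\re q_n\le0$ for some $n$. Then both sums $\re q_n+\re q_{n\pm1}$ vanish. By (\ref{q}), $r_n=r_{n+1}=1$, and so $q_n=1$, which is absurd.

Hence $\re q_n=a$ and $\re r_n=1-4a$ for all $n$. It follows that $r_{n+1}$ is $r_n$ or $\bar r_n$. In the second case $q_n=1$, so $a=1$ and $\re r_n=-3$, which is impossible. Therefore $r_n$ is independent of $n$, contrary to Lemma \ref{second}.

All cases lead to a contradiction, and Theorem \ref{main} is proved.\qed

\section{Proof of Theorem \ref{points} and Corollary \ref{cor}}\label{last}

We use two standard facts about $\mu$, see \cite{BLS,KM}. Write $z_n=f^n(z)$ and $G^+=G_1^+$.

{\bf (E)}. The conditional measures of $\mu$ on unstable manifolds are proportional to the Laplacian of $G^+$ along these manifolds. In particular, if $\mu(Y)=0$, then for $\mu$-almost every $z$ the Laplacian of $G^+|_{W^u(z)}$ gives no mass to $Y\cap W^u(z)$.

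{\bf (F)}. Almost every $z$ is the center of a Lyapunov chart
$$\Pi_z=\{|u|\le\varrho(z),\ |s|\le\varrho(z)\}.$$
Call $\{|u|=\varrho(z)\}$ the {\it side} of $\Pi_z$. The charts have the following properties.
\begin{enumerate}
\item The set $f(\Pi_z)$ meets $\partial\Pi_{z_1}$ only in the side, and the image of the side of $\Pi_z$ is disjoint from $\Pi_{z_1}$.
\item The points whose forward (backward) orbits stay in the successive charts form the local stable (unstable) manifold $W^s_{loc}(z)$ ($W^u_{loc}(z)$). The manifold $W^u_{loc}(z)$ is a graph over the $u$-disk.
\item If the first $n$ backward iterates of a point of $\Pi_z$ stay in the charts, then this point is within distance $C\kappa^n$ of the point of $W^u_{loc}(z)$ with the same $u$-coordinate. Here $C$ and $\kappa<1$ do not depend on $z$.
\item For large $n$, the map $f^{-n}$ sends a given compact subset of $W^u(z)$ into the interior of $W^u_{loc}(z_{-n})$, and the diameter of the image tends to zero. The same holds for $f^n$ and stable manifolds.
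\end{enumerate}

\begin{proof}[Proof of Theorem \ref{points}]
By Theorem \ref{main}, condition (3) of Theorem \ref{bs} fails. By ergodicity, almost every $W^u(z)$ contains a Jordan domain which meets $K^+$ and has its boundary in $U^+$. By the minimum principle, $G^+$ is not harmonic in this domain. So (E) shows that the points $z$ which are surrounded in $W^u(z)$ by a Jordan curve lying in $U^+$ form a set of positive measure.

By (F4) and the invariance of $\mu$, we obtain a set $E^u$ with $\mu(E^u)>0$ and a number $\delta>0$ as follows. Every $z\in E^u$ is surrounded in the interior of $W^u_{loc}(z)$ by a Jordan curve $\gamma_z$ on which $G^+\ge\delta$.

The same argument applies to $f^{-1}$, which is conjugate to a conservative H\'enon map. It gives a set $E^s$ of positive measure whose points are surrounded in their local stable manifolds by Jordan curves lying in $U^-$.

Let $z$ be a typical point. Its backward orbit visits $E^s$ infinitely often. The forward images of the corresponding curves are arbitrarily small Jordan curves around $z$ in $W^s_{loc}(z)\cap U^-$. Hence $K\cap W^s_{loc}(z)$ contains no non-degenerate continuum through $z$.

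Suppose that the component of $K$ containing $z$ is not a point. Then there is a non-degenerate continuum $Z_0\subset K\cap\Pi_z$ containing $z$. Define $Z_{n+1}$ to be the component of $f(Z_n)\cap\Pi_{z_{n+1}}$ that contains $z_{n+1}$. As $Z_0\not\subset W^s_{loc}(z)$, some $f(Z_n)$ is not contained in $\Pi_{z_{n+1}}$. By (F1), for all large $n$ the continuum $Z_n$ joins $z_n$ to the side of $\Pi_{z_n}$.

Choose a large $n$ with $z_n\in E^u$. Consider the domain in $\Pi_{z_n}$ where $u$ lies inside the projection of $\gamma_{z_n}$. It contains $z_n$ and does not meet the side. So $Z_n$ has a point on the cylinder over the projection of $\gamma_{z_n}$. By (F3), this point is within $C\kappa^n$ of $\gamma_{z_n}$. Since $G^+$ is uniformly continuous on bounded sets, $G^+\ge\delta/2$ at this point if $n$ is large enough. This contradicts $Z_n\subset K$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
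If $f$ is conservative, then $\chi^+\ne\log d$ by Theorems \ref{main} and \ref{bs}. So $\chi^+>\log d$ by (\ref{exp}).

For an arbitrary H\'enon map, (\ref{exp}) gives $\chi^+-\chi^-\ge2\log d$. Equality would mean that $\chi^+=-\chi^-=\log d$. Then $f$ would be conservative, contrary to the first statement.
\end{proof}

\begin{thebibliography}{HO2}

\bibitem[BLS]{BLS} E. Bedford, M. Lyubich, J. Smillie, Polynomial diffeomorphisms of $\C^2$. IV: The measure of maximal entropy and laminar currents. Invent. Math. 112 (1993), 77--125.

\bibitem[BS1]{BS1} E. Bedford, J. Smillie, Polynomial diffeomorphisms of $\C^2$: currents, equilibrium measure and hyperbolicity. Invent. Math. 103 (1991), 69--99.

\bibitem[BS3]{BS3} E. Bedford, J. Smillie, Polynomial diffeomorphisms of $\C^2$. III: Ergodicity, exponents and entropy of the equilibrium measure. Math. Ann. 294 (1992), 395--420.

\bibitem[BS5]{BS5} E. Bedford, J. Smillie, Polynomial diffeomorphisms of $\C^2$. V: Critical points and Lyapunov exponents. J. Geom. Anal. 8 (1998), 349--383.

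\bibitem[BS6]{BS6} E. Bedford, J. Smillie, Polynomial diffeomorphisms of $\C^2$. VI: Connectivity of $J$. Ann. of Math. 148 (1998), 695--735.

\bibitem[BS7]{BS7} E. Bedford, J. Smillie, Polynomial diffeomorphisms of $\C^2$. VII: Hyperbolicity and external rays. Ann. Sci. \'Ecole Norm. Sup. 32 (1999), 455--497.

\bibitem[CD]{CD} S. Cantat, R. Dujardin, Multiplier rigidity for complex H\'enon maps. arXiv:2603.09445.

\bibitem[FM]{FM} S. Friedland, J. Milnor, Dynamical properties of plane polynomial automorphisms. Ergodic Theory Dynam. Systems 9 (1989), 67--99.

\bibitem[HO1]{HO1} J. H. Hubbard, R. W. Oberste-Vorth, H\'enon mappings in the complex domain. I: The global topology of dynamical space. Publ. Math. IH\'ES 79 (1994), 5--46.

\bibitem[HO2]{HO2} J. H. Hubbard, R. W. Oberste-Vorth, H\'enon mappings in the complex domain. II: Projective and inductive limits of polynomials. In: Real and Complex Dynamical Systems, Kluwer, 1995, 89--132.

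\bibitem[KM]{KM} A. Katok, L. Mendoza, Dynamical systems with nonuniformly hyperbolic behavior. Supplement to: A. Katok, B. Hasselblatt, Introduction to the Modern Theory of Dynamical Systems, Cambridge Univ. Press, 1995.

\bibitem[LP]{LP} G. Levin, F. Przytycki, On invariant measures of ``satellite'' infinitely renormalizable quadratic polynomials. arXiv:2212.13070.

\bibitem[LR]{LR} M. Lyubich, J. W. Robertson, The critical locus and rigidity of foliations of complex H\'enon maps. Preprint.

\bibitem[X]{X} J. X\'enelkis de H\'enon, H\'enon maps: a list of open problems. arXiv:2312.03907.

\end{thebibliography}

\end{document}
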